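\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\EF}{\mathcal E^{\rm F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{\bf The $B^{2/5}$ Law and the Condensation of Bulk Matter\\ in Strong Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Neutral matter with $K$ classical nuclei of charge $Z$ is studied in a magnetic field $B\gg Z^3$. We prove that its ground state energy is given asymptotically, and uniformly in $K$ and $Z$, by a new functional. In the thermodynamic limit the energy per nucleus is $-(c_*+o(1))Z^{9/5}B^{2/5}$, even for hydrogen, and $c_*$ is strictly larger than the constant of the uniform gas model. For fixed $Z$ and bounded density we also find the asymptotic free energy and the temperature at which the plasma condenses.
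\end{abstract}

\section{Introduction}

Around 1970 Kadomtsev, Kudryavtsev and Ruderman \cite{Ka,KK,Ru} predicted that a very strong magnetic field turns matter into a tightly bound system of chains. The energy of an atom grows only like $(\ln B)^2$, but the energy per atom of a large molecule should saturate at a value of order $-Z^{9/5}B^{2/5}$. Lai and Salpeter \cite{LS} inferred that a plasma in such a field condenses at temperatures that grow like a power of $B$. Whether the surface of a neutron star is gaseous or condensed depends on these effects, see \cite{Lai,ML}.

The rigorous theory has dealt with a fixed number of nuclei. Lieb, Solovej and Yngvason \cite{LSYa,LSYb} classified the ground states as $Z\to\infty$ for all $B$, and found strong molecular binding for $B\gg Z^3$. Their theory is refined in \cite{HS1}, and atoms of fixed charge are treated in \cite{BSY}. For the magnetic Thomas-Fermi model a thermodynamic limit was obtained in \cite{Na}. Hauksson and Yngvason \cite{HY} derived that model from quantum statistical mechanics at nonzero temperature for $B\ll Z^3$. They asked about stronger fields, the canonical free energy, and infinitely many nuclei. The predictions above involve all three, and to our knowledge they have not been derived from the Schr\"odinger equation. We do so here, with sharp constants and without assuming that $Z$ is large.

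A heuristic argument suggests the form of the answer. Suppose the nuclei are a distance $\ell$ apart and the electrons are in the lowest Landau band. The Fermi momentum is then $p_{\rm F}\sim Z/(B\ell^3)$. Balancing $Zp_{\rm F}^2$ against $Z^2/\ell$ gives
\begin{equation}\label{scales}
\ell=Z^{1/5}B^{-2/5},\qquad Z^2/\ell=Z^{9/5}B^{2/5},\qquad
(p_{\rm F}\ell)^{-1}\sim h:=(B/Z^3)^{1/5}.
\end{equation}
Thomas-Fermi theory belongs to the limit $h\to0$. If $h\to\infty$, an electron is spread over many nuclei along the field, while it can still be localized across the field at no cost. The nuclei thus see a cylindrical background, in which they arrange themselves as classical point charges. Both densities may vary along the field on the scale $h\ell$. This is the Fermi wavelength, so the longitudinal motion has to be kept quantum mechanical. A piece of matter of this length holds about $h$ nuclei per chain, and saturation should occur at $K\sim h$.

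To make this precise we use units with $\hbar=2m_e=e=k_{\rm B}=1$ and write $x=(y,s)\in\R^2\times\R$, with the field along the $s$-axis. Let $P_B=[(p+\frac B2(-y_2,y_1,0))\cdot\boldsymbol\sigma]^2$ be the Pauli operator. For positive integers $Z,K$ and $N=ZK$ the Hamiltonian on $\bigwedge^NL^2(\R^3;\mathbb C^2)$ is
\begin{equation}\label{ham}
H_{X,Z,B}=\sum_{i=1}^NP_{B,i}-\sum_{i,k}\frac Z{|x_i-X_k|}+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{Z^2}{|X_k-X_l|}.
\end{equation}
The ground state energy is $E^{\rm QM}(K,Z,B)=\inf_X\inf\operatorname{spec}H_{X,Z,B}$. There is no restriction on the nuclear positions $X=(X_1,\dots,X_K)$.

For functions $f\ge0$ on $\R^2$ or $\R^3$ put $A(f)=\int(f+f^{5/3})$, and let $\M$ be the class with $A(f)<\infty$. Put $D(f,g)=\frac12\iint f(x)g(x')|x-x'|^{-1}$ and $D(f)=D(f,f)$. A finite point process $\PP$ in $\R^3$ with mean density $n\in\M$ has the indirect energy
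\[
I(\PP)=\EE\sum_{k<l}|X_k-X_l|^{-1}-D(n).
\]
Let $\I(n)$ be its infimum at given $n$; the number of points may fluctuate. For a cylinder with profile $f$ on $\R^2$, and for a density $n$ on $\R^3$, define
\begin{equation}\label{W}
W[f]=\lim_{l\to\infty}l^{-1}\I(f\otimes1_{[0,l]}),\qquad \W(n)=\int W[n(\cdot,s)]\,ds.
\end{equation}
The two-dimensional Coulomb energy of the cross sections of a charge density $\sigma$ is
\begin{equation}\label{Dperp}
D_\perp(\sigma)=\sup_{\phi\in C_0^\infty(\R^3)}\Big\{\int\phi\sigma-\frac1{8\pi}\int|\nabla_y\phi|^2\Big\}.
\end{equation}
As in \cite{LSYa}, the electrons are described by a measurable family of operators $0\le\gamma_y\le1$ on $L^2(\R)$, with density $\rho_\gamma(y,s)=\gamma_y(s,s)/2\pi$. The {\it filament functional} is
\begin{equation}\label{func}
\EF[\gamma,n]=\frac1{2\pi}\int\tr(-\partial_s^2\gamma_y)\,dy+\W(n)+D_\perp(n-\rho_\gamma).
\end{equation}
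It contains no parameters. We call $(\gamma,n)$ {\it admissible} if $\rho_\gamma,n\in\M$ have compact support and (\ref{func}) is finite. Let
\begin{equation}
E^{\rm F}(m)=\inf\Big\{\EF[\gamma,n]:\ (\gamma,n)\text{ admissible},\ \int\rho_\gamma\le m\Big\},\qquad
c_*=-\inf_{m>0}\frac{E^{\rm F}(m)}m.
\end{equation}
Finally, put $e(m)=E^{\rm F}(m)/m$ for $0<m<\infty$, $e(0)=0$ and $e(\infty)=-c_*$.

\begin{thm}[The $B^{2/5}$ law]\label{main}
Let $K,Z,B$ vary in any way such that $B/Z^3\to\infty$ and $K/h\to m\in[0,\infty]$. Then
\begin{equation}
\frac{E^{\rm QM}(K,Z,B)}{KZ^{9/5}B^{2/5}}\to e(m).
\end{equation}
In particular, uniformly in $Z\geq1$ as $B/Z^3\to\infty$,
\begin{equation}\label{bulk}
\lim_{K\to\infty}K^{-1}E^{\rm QM}(K,Z,B)=-(c_*+o(1))\,Z^{9/5}B^{2/5}.
\end{equation}
The constant satisfies $0.387<c_*<0.53$.
\end{thm}

In our units the customary uniform gas model gives the constant $0.344$, cf.\ \cite[Eq.~(2.8)]{LS}. That model is therefore not asymptotically exact.

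At temperature $T>0$ we confine the system to a cube $\Lambda$ of volume $K/\varrho$, with Dirichlet conditions, and let the nuclei move classically. The canonical partition function is
\[
\ZZ=\frac1{K!}\int_{\Lambda^K}\tr\exp(-H_{X,Z,B}/T)\,dX .
\]
Let $\ZZ_0$ be the same quantity without the Coulomb terms. The excess free energy $F^{\rm ex}=-T\ln(\ZZ/\ZZ_0)$ would not change if the nuclear momenta were included. Let $\bar E$ be the thermal average of $H_{X,Z,B}$, and put
\begin{equation}\label{Tc}
T_{\rm c}=\frac{c_*\,Z^{9/5}B^{2/5}}{(Z+1)\ln(B^{6/5}/\varrho)} .
\end{equation}

\begin{thm}[Magnetic condensation]\label{cond}
Fix $Z$. If $B\to\infty$ with $\varrho$ bounded above and $T/T_{\rm c}\to t\in(0,\infty)$, then
\begin{equation}
\limsup_{K\to\infty}\Big|\frac{F^{\rm ex}}{KZ^{9/5}B^{2/5}}+c_*(1-t)_+\Big|\to0 .
\end{equation}
In the same sense $\bar E/(KZ^{9/5}B^{2/5})$ tends to $-c_*$ if $t<1$ and to $0$ if $t>1$.
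\end{thm}

The thermodynamic limit is taken first here. Thus, as $B\to\infty$, the whole cohesive energy is released at the single temperature $T_{\rm c}$. At fixed density this temperature is far above the ionization energy of an atom.

The proof is arranged as follows. Section 2 establishes the properties of (\ref{func}). In Section 3 we remove the electron correlations. The Lieb-Oxford inequality is of no use for this at fixed $Z$, since its error term is of leading order. We replace it by a bound that uses the kinetic energy in one direction. Section 4 contains the comparison with the filament functional, with errors proportional to $K$. Both theorems are deduced in Section 5.

\section{The filament functional}

Constants are denoted by $C$, with subscripts showing what they depend on. For $\omega\geq0$ let $D_\omega$ and $I_\omega$ be defined like $D$ and $I$, with the kernel $e^{-\omega|x|}/|x|$. Then
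\begin{equation}\label{dual}
D_\omega(\sigma)=\sup_\phi\Big\{\int\phi\sigma-\frac{\|\phi\|_\omega^2}{8\pi}\Big\}
=2\pi\sup_\phi\frac{(\int\phi\sigma)^2}{\|\phi\|_\omega^2},\qquad
\|\phi\|_\omega^2=\int(|\nabla\phi|^2+\omega^2\phi^2).
\end{equation}
In particular $D_\omega\le D\le D_\perp$. We write $f^h(y,s)=f(y,s/h)$. This stretching multiplies $A$, $\W$ and $D_\perp$ by $h$. We shall often use the cutoff
\begin{equation}\label{eta}
\eta_R(y)=\min\Big\{1,\frac{(\ln(2R/|y|))_+}{\ln R}\Big\},\qquad \int_{\R^2}|\nabla\eta_R|^2=\frac{2\pi}{\ln R}.
\end{equation}
It equals $1$ for $|y|\le2$. Inserting multiples of $\eta_R$ in (\ref{Dperp}) shows that $\int n=\int\rho_\gamma$ for admissible pairs.

We first recall some facts about $\I$ from \cite{LLS}. The formula of Fefferman and de la Llave \cite{FL} reads
\begin{equation}\label{fdl}
\frac1{|x|}=\frac1\pi\int_0^\infty 1_{B_r}*1_{B_r}(x)\,\frac{dr}{r^5},
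\end{equation}
where $B_r$ is the ball of radius $r$. If $N_{u,r}$ counts the points in $u+B_r$ and $\nu_{u,r}=\EE N_{u,r}$, it gives
\begin{equation}\label{var}
I(\PP)=\frac1{2\pi}\iint(\Var N_{u,r}-\nu_{u,r})\,\frac{du\,dr}{r^5},\qquad
\Var N-\nu\ge-\min(\nu,\nu^2).
\end{equation}
By the Hardy-Littlewood maximal inequality, $\iint\min(\nu,\nu^2)r^{-5}du\,dr\le C\int n^{4/3}$. A Poisson process has $I=0$, and $I$ is additive under independent superposition. Hence
\begin{equation}\label{sub}
-C\int n^{4/3}\le\I(n)\le0,\qquad \I(n+n')\le\I(n)+\I(n').
\end{equation}
So $\I$ is decreasing, and the limit in (\ref{W}) exists and equals the infimum over $l$. Keeping each point independently with probability $t$, or $n'/n$, gives
\begin{equation}\label{thin}
\I(tn)\le t^2\I(n)\quad(0\le t\le1),\qquad \I(n')\le\I(n)+2D(n,n-n')\quad(0\le n'\le n).
\end{equation}

The next lemma is a variant of the localization methods of Conlon, Lieb and Yau \cite{CLY} and of Graf and Schenker \cite{GS}. Take a stationary isotropic Poisson process of planes, such that a segment of length $r$ meets $\omega r$ planes on average. Almost surely it cuts $\R^3$ into a locally finite family of bounded convex cells $c$ \cite[Sect.~10.3]{SW}. We denote the average over the planes by $\EE_\omega$.

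\begin{lem}[Decoupling by random planes]\label{planes}
If $\PP$ has density $n\in\M$, then
\[
\I(n)\le\EE_\omega\sum_c\I(n1_c)\le I_\omega(\PP)\le I(\PP)+\frac\omega2\int n .
\]
\end{lem}

\begin{proof}
The first inequality follows from (\ref{sub}). Two points lie in the same cell with probability $e^{-\omega|x-x'|}$. Hence the restrictions of $\PP$ to the cells satisfy $\EE_\omega\sum_cI(\PP|_c)=I_\omega(\PP)$, which gives the second. The third holds because $(1-e^{-\omega|x|})/|x|$ is positive definite and equals $\omega$ at the origin.
\end{proof}

Part (ii) of the following lemma is an anisotropic version of the local density approximation of \cite{LLS}.

\begin{lem}[Continuity and locality]\label{local}
For every $\eps>0$ there are $C_\eps,l_\eps$ such that for all $n,n'\in\M$:

\noindent(i) $\I(n')\le\I(n)+\eps A(n)+C_\eps\int(n-n')_+^{q}$ for $q=4/3$ and for $q=1$. The same holds with $W$ or $\W$ in place of $\I$.

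\noindent(ii) $|\I(n)-\W(n)|\le\eps A(n)+C_\eps\sup_{|t|\le l_\eps}\|n-n(\cdot+te_3)\|_1$.

\noindent(iii) There is a process with density $n$ such that $I(\PP)\le\I(n)+\eps A(n)$ and the total number of points has variance at most $C_\eps A(n)$.
\end{lem}

\begin{proof}
It suffices to obtain a fixed multiple of $\eps$. Call a cell good if its diameter is at most $R$ and $A_c:=A(n1_c)\le M$. The probability that the cell containing $x$ has diameter above $R$ is independent of $x$ and tends to $0$ as $R\to\infty$. The remaining bad cells satisfy $\int_cn^{4/3}\le|c|^{1/5}A_c^{4/5}\le C_RM^{-1/5}A_c$. By (\ref{sub}) and Lemma \ref{planes} we can therefore choose $\omega$, then $R$, then $M$, depending only on $\eps$, so that
\begin{equation}\label{good}
\EE_\omega\sum_{c\ \rm good}\I(n1_c)\le\I(n)+\eps A(n).
\end{equation}

(i) By monotonicity we may assume $d=n-n'\ge0$. On a good cell the inequalities of Hardy-Littlewood-Sobolev, H\"older and Young give
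\[
2D(n1_c,d1_c)\le C_RA_c^{3/4}\Big(\int_cd^{4/3}\Big)^{3/4}\le\eps A_c+C_\eps\int_cd^{4/3},
\]
where we used $A_c^{3/4}\le M^{1/2}A_c^{1/4}$. Now combine $\I(n')\le\sum_{\rm good}\I(n'1_c)$ with (\ref{thin}) and (\ref{good}). The case $q=1$ follows from $d^{4/3}\le an^{5/3}+d/a$ with $a$ small. Applying the result to long cylinders gives it for $W$, and integration gives it for $\W$. In particular $W$ is continuous on $L^1\cap L^{5/3}$, so the integrand in (\ref{W}) is measurable.

(ii) Cut $\R$ into intervals $I_j$ of length $l$ with a uniformly random offset, and let $n_j=n1_{\R^2\times I_j}$. A good cell is split with probability at most $R/l$. For $l=l_\eps$ large, (\ref{sub}) and (\ref{good}) yield an offset with
\begin{equation}\label{slab}
\I(n)\le\sum_j\I(n_j)\le\I(n)+2\eps A(n).
\end{equation}
Applied to long cylinders this shows $0\le l^{-1}\I(f\otimes1_{[0,l]})-W[f]\le2\eps A(f)$. For $s\in I_j$ compare $n_j$ with $n(\cdot,s)\otimes1_{I_j}$, using (i) with $q=1$ in both directions, and average over $s$. We get
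\[
\Big|\I(n_j)-\int_{I_j}W[n(\cdot,s)]\,ds\Big|\le4\eps A(n_j)+\frac{C_\eps}l\int_{I_j}\int_{I_j}\|n(\cdot,s)-n(\cdot,s')\|_1\,ds\,ds' .
\]
Sum over $j$ and use (\ref{slab}).

(iii) Fix planes for which the sum in (\ref{good}) is at most its average. Superpose independent processes: a Poisson process on the bad cells, and on each good cell a process $\PP_c$ with $I(\PP_c)\le\min\{0,\I(n1_c)+\eps A_c\}$. Let $N_c$ be the number of points of $\PP_c$. In (\ref{var}) keep the balls of radius $r\in[2R,3R]$ that contain $c$, and use the lower bound for all others. This gives
\[
0\ge I(\PP_c)\ge (CR)^{-1}\Big(\Var N_c-\int_cn\Big)-C\int_cn^{4/3}.
\]
Thus $\Var N_c\le C_RA_c$, and the variances add.
\end{proof}

For a configuration $X$ of unit charges and a background $\rho\in\M$ we write
\[
J(X,\rho)=\sum_{k<l}\frac1{|X_k-X_l|}-\sum_k\int\frac{\rho(x)\,dx}{|x-X_k|}+D(\rho).
\]
If $X$ is distributed according to $\PP$, with density $n$, then
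\begin{equation}\label{EJ}
\EE J(X,\rho)=I(\PP)+D(n-\rho).
\end{equation}

\begin{lem}[Bounds for the filament energy]\label{const}
We have $0.387<c_*<0.53$, and $E^{\rm F}$ is continuous on $(0,\infty)$.
\end{lem}

\begin{proof}
Let $f,g$ be bounded probability densities of compact support on $\R^2$, let $\lambda>0$, and put $\mathcal L(f,g)=\iint f(y)g(y')\ln|y-y'|$. Consider the points $(Y_k,(k+\xi)/\lambda)$, $0\le k<j$, with independent $Y_k$ of law $g$ and $\xi$ uniform in $[0,1]$. Their density is $\lambda g\otimes1_{[0,l]}$ with $l=j/\lambda$. Their repulsion is at most $\lambda j(\ln j+\gamma_{\rm E}-1+o(1))$, where $\gamma_{\rm E}$ is Euler's constant. The direct term is $\lambda^2l(\ln2l-1-\mathcal L(g,g)+o(1))$. Hence
\[
W[\lambda g]\le\lambda^2\big(\ln(\lambda/2)+\gamma_{\rm E}+\mathcal L(g,g)\big).
\]
Take $\gamma_y=\chi\,1(|p_3|\le2\pi^2\lambda f(y))\,\chi$ and $n=\lambda\chi^2g$, where $\chi(s)$ equals $1$ on a long interval and falls to zero over unit length. Then $\rho_\gamma=\lambda\chi^2f$ and $D_\perp(n-\rho_\gamma)\le-\lambda^2\mathcal L(f-g,f-g)\int\chi^4$. Let the interval grow, and then let $g$ concentrate at the origin. We obtain
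\[
-c_*\le\frac{4\pi^4}3\lambda^2\int f^3+\lambda\Big(\ln\frac\lambda2+\gamma_{\rm E}+2\int f\ln|y|-\mathcal L(f,f)\Big).
\]
By truncation we may insert $f=e^{-|y|^2/R^2}/(\pi R^2)$. The right side becomes
\[
\frac{4\pi^2\lambda^2}{9R^4}+\lambda\ln\big(2^{-3/2}e^{\gamma_{\rm E}/2}\lambda R\big).
\]
Its minimum is $-\frac54(36\pi^{-2}e^{-6-2\gamma_{\rm E}})^{1/5}=-0.3871\ldots$.

For the other bound we use that the one-dimensional Lieb-Thirring constant is at most $1.456$ times the semiclassical one \cite{FHJN}. The first term of (\ref{func}) is thus at least $\kappa\int\rho_\gamma^3$, with $\kappa=4\pi^4/(3\cdot1.456^2)$. Teller's no-binding theorem holds for this kinetic energy (\cite[Sect.~III]{L1}, \cite{LSYb}). It says that $\kappa\int\rho^3+J(X,\rho)\ge e_1\#X$, where $e_1$ is the infimum of the left side for one nucleus. By (\ref{EJ}),
\[
\kappa\int(\rho_\gamma^h)^3+\I(n^h)+D(n^h-\rho_\gamma^h)\ge e_1h\int n .
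\]
Divide by $h$ and let $h\to\infty$. Lemma \ref{local} (ii) and $D\le D_\perp$ give $c_*\le-e_1$. To estimate $e_1$, use $D(\rho)\ge2D(\rho,\rho_a)-D(\rho_a)$ with $\rho_a=a^2e^{-a|x|}/(4\pi|x|)$ and minimize pointwise:
\[
-e_1\le\frac a4+\frac{1.456}{3\pi^2}\int\Big(\frac{e^{-a|x|}}{|x|}\Big)^{3/2}dx
=\frac a4+1.456\,\frac2{3\sqrt\pi}\Big(\frac2{3a}\Big)^{3/2}.
\]
This is below $0.53$ for $a=5/4$.\footnote{The recent sharp Lieb-Thirring constant \cite{RS} replaces $1.456$ by $2/\sqrt3$ and gives $c_*<0.48$.}

Finally let $0<t\le1$. Replace $\gamma_y(s,s')$ by $t^2\gamma_y(ts,ts')$ and $n(y,s)$ by $t^2n(y,ts)$. The mass is multiplied by $t$, and by (\ref{thin}) the new energy is at most $t^3\EF[\gamma,n]$. Hence
\begin{equation}\label{scal}
E^{\rm F}(m)\le E^{\rm F}(tm)\le t^3E^{\rm F}(m),
\end{equation}
which implies continuity.
\end{proof}

\section{Mean field theory}

From now on lengths are measured in units of $\ell$, energies in units of $Z^2/\ell$ and charges in units of $Z$. The Hamiltonian (\ref{ham}) becomes
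\[
H=\frac{h^2}Z\sum_iP_i-\frac1Z\sum_{i,k}\frac1{|x_i-X_k|}+\frac1{Z^2}\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac1{|X_k-X_l|},
\]
with $P=P_b$ and $b=Zh$. We assume $h\ge1$. If $\Pi$ projects onto the lowest Landau band, then $P\ge p_3^2+2b(1-\Pi)$.

To a one-particle density matrix $0\le\Gamma\le1$ we associate the kinetic energy $\T=\T(\Gamma)=Z^{-1}h^2\tr P\Gamma$ and the charge density $\rho=\rho_\Gamma=Z^{-1}\Gamma(x,x)$, summed over spin. By the magnetic Lieb-Thirring inequality \cite{LSYb}, the negative eigenvalues of $P-V$, $V\geq0$, have sum at least $-C\int(bV^{3/2}+V^{5/2})$. Thus $\T\ge\int\rho V-C\int(V^{3/2}+V^{5/2})$. Taking for $V$ a small multiple of $\rho^{2/3}$ gives the first of the bounds
\begin{equation}\label{kin}
A(\rho)\le C\Big(\T+\int\rho\Big),\qquad h^2\|\partial_s\sqrt\rho\|_2^2\le\T .
\end{equation}
The second is the Hoffmann-Ostenhof inequality.

Exchange estimates adapted to strong fields appear in \cite{LSYa,HS2}. We need one whose error is extensive and small even for $Z=1$. The idea is that particles which are delocalized in one direction have locally at least Poissonian number fluctuations.

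\begin{lem}[Correlation bound]\label{corr}
For every $\eps>0$ there is $C_\eps$ such that every $N$-particle state with one-particle density $\rho_1\in\M$ satisfies
\[
\Big\langle\sum_{i<j}\frac1{|x_i-x_j|}\Big\rangle\ge D(\rho_1)-\eps A(\rho_1)-C_\eps\Big\langle\sum_ip_{i,3}^2\Big\rangle .
\]
\end{lem}

\begin{proof}
We begin with a fact about random integers $Y\geq0$. For every $a>0$ there is $\xi\in(0,1)$ with this property: if $\EE Y\le1/a$, and the law of $Y$ is within $\xi$ in total variation of a mixture of Poisson laws, then
\begin{equation}\label{mix}
\Var Y-\EE Y\ge-a^2 .
\end{equation}
Otherwise there are counterexamples $Y_j$ with $\xi_j\to0$. Their second moments are bounded, so a subsequence converges in law and the means converge. The limit has $\Var Y\le\EE Y-a^2$. The mixing measures are tight, so the limit is also a Poisson mixture. But such a mixture has $\Var Y\ge\EE Y$, a contradiction.

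By adding an auxiliary variable we may assume that the state is a vector $\Psi$. Fix $0<\delta<1<R$ and $0<a<1$, and put $L=4R/\xi$. Let $\mathcal C_u$ be the cylinder with center $u$, radius $R$ and length $L$ along the $s$-axis. Let $Q$ be the orthogonal projection that averages a function over $s$ inside $\mathcal C_u$ and leaves it unchanged outside. By Poincar\'e's inequality,
\[
\|\Psi-Q^{\otimes N}\Psi\|^2\le\sum_i\|(1-Q_i)\Psi\|^2\le k(u):=\frac{L^2}{\pi^2}\sum_i\int_{x_i\in\mathcal C_u}|p_{i,3}\Psi|^2 .
\]
Suppose $k(u)\le\xi^2/4$. The position distributions of $\Psi$ and of the normalized vector $Q^{\otimes N}\Psi$ then differ by at most $\xi/2$ in total variation. In the second distribution, condition on which particles lie in $\mathcal C_u$ and on their $y$-coordinates. Their $s$-coordinates are then independent and uniform. For $r\le R$, the count $N_{u,r}$ is therefore conditionally a sum of independent Bernoulli variables with parameters at most $2R/L=\xi/2$. The distance of such a sum from a Poisson law is at most the largest parameter \cite{BH}. Hence (\ref{mix}) applies to $N_{u,r}$ in the state $\Psi$ whenever $\nu_{u,r}\le1/a$.

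If $\nu<a$, or $\nu>1/a$, or $k(u)>\xi^2/4$, we use the bound in (\ref{var}) instead. In all cases, for $r\le R$,
\[
\Var N_{u,r}-\nu_{u,r}\ge-a\nu_{u,r}-a^{2/3}\nu_{u,r}^{5/3}-4k(u)/(a\xi^2).
\]
Use this in (\ref{var}) for $\delta\le r\le R$. For $r<\delta$ use the bound $-\nu^{5/3}$, and for $r>R$ the bound $-\nu$. We have $\int\nu\,du=|B_r|\int\rho_1$ and $\int\nu^{5/3}du\le|B_r|^{5/3}\int\rho_1^{5/3}$. So the indirect energy is at least
\[
-C(\delta+a^{2/3}R)\int\rho_1^{5/3}-C(R^{-1}+a/\delta)\int\rho_1-C_{\delta,R,a}\Big\langle\sum_ip_{i,3}^2\Big\rangle .
\]
Choose $\delta$ and $R$, and then $a$.
\end{proof}

For $0<\delta\le1$ let $g=|B_\delta|^{-1}1_{B_\delta}$. We write $\mu=\sum_k\delta_{X_k}$, $\mu_g=\mu*g$ and $\rho_g=\rho*g$.

\begin{lem}[Smearing]\label{smear}
For all $X=(X_1,\dots,X_K)$ and $\rho\in\M$,
\begin{align}
J(X,\rho)&\ge D(\mu_g-\rho_g)-KD(g)-C\delta^{1/5}(K+A(\rho)),\label{sm1}\\
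A(\mu_g)&\le C_\delta\big(J(X,\rho)_++K+A(\rho)\big).\label{sm2}
\end{align}
\end{lem}

\begin{proof}
Put $G=g*g$ and $v_\delta=|x|^{-1}-|x|^{-1}*G$. This radial function vanishes for $|x|\ge2\delta$, and by Newton's theorem
\[
v_\delta''(t)/t=2t^{-4}\int_{|x|>t}G+4\pi G(t)/t .
\]
The right side is decreasing and at most $Ct^{-4}$. The second radial derivative of $1_{B_r}*1_{B_r}$ is $\frac\pi2t\,1(t<2r)$. Therefore, as in \cite{HS3}, $v_\delta=\int1_{B_r}*1_{B_r}\,d\alpha(r)$ for a positive measure $\alpha$ on $(0,\delta]$ with $\alpha((r,\delta])\le Cr^{-4}$.

Let $N=\mu(u+B_r)$ and $\nu=\int_{u+B_r}\rho$. Then
\[
J(X,\rho)-D(\mu_g-\rho_g)+KD(g)=\frac12\iint[(N-\nu)^2-N]\,du\,d\alpha(r).
\]
The bracket equals $(N-1-\nu)^2+(N-1)-2\nu$, so it is at least $-2\nu1(N\ge1)$. By H\"older's inequality, $\int\nu1(N\ge1)\,du\le|B_r|^{7/5}K^{2/5}\|\rho\|_{5/3}$. Since $\int r^{21/5}d\alpha\le C\delta^{1/5}$, (\ref{sm1}) follows.

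Now expand $J$ by (\ref{fdl}). Use the same estimate for $r<1$, and $\int N\,du=K|B_r|$ for $r>1$. This gives $\int_1^2\!\int(N-\nu)^2du\,dr\le C(J_++K+A(\rho))$. Since $N$ is an integer, $N^{5/3}\le(2\nu)^{5/3}+4(N-\nu)^2$. Also $\mu_g(u)\le N/|B_\delta|$ for $r\ge1$. This proves (\ref{sm2}).
\end{proof}

\begin{cor}[Mean field bound]\label{mf}
As $h\to\infty$, uniformly in $Z,K,X$ and the state,
\begin{equation}\label{mfb}
\langle H\rangle\ge\T+J(X,\rho)-o(1)(K+\T)\ge\tfrac12\T-CK .
\end{equation}
If $h$ is large and $\langle H\rangle\le K$, then $\T$, $A(\rho)$ and $J(X,\rho)$ are at most $CK$.
\end{cor}

\begin{proof}
Apply Lemma \ref{corr} with $\rho_1=Z\rho$. After division by $Z^2$ its error is at most $\eps A(\rho)+C_\eps h^{-2}\T$, so (\ref{kin}) gives the first inequality. The second follows from (\ref{kin}) and (\ref{sm1}) with a small fixed $\delta$.
\end{proof}

\section{The high field limit}

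We use the coherent states $\varphi_y\in L^2(\R^2;\mathbb C^2)$ of the lowest Landau level. They satisfy
\[
|\varphi_y(y')|^2=G_b(y'-y),\quad G_b(y)=\frac b{2\pi}e^{-b|y|^2/2},\qquad
\Pi=\frac b{2\pi}\int|\varphi_y\rangle\langle\varphi_y|\,dy,
\]
and $|(\Pi f)(y)|^2=\frac b{2\pi}|\langle\varphi_y,f\rangle|^2$. We denote by $\Gamma_g$ the average of $\Gamma$ over magnetic translations with weight $g$. It has density $\rho_g$ and the same kinetic energy as $\Gamma$.

\subsection{Lower bound}

Tile $\R^3$ by translates of $[0,1)^2\times[0,h)$, which we call {\it needles}. We write $\rho(\Omega)=\int_\Omega\rho$. Besides bounding the energy, the next theorem shows that all binding takes place in a set of volume $O(K)$. This is needed at nonzero temperature.

\begin{thm}[Uniform lower bound]\label{lower}
For every $\eps>0$ there is $C_\eps$ such that the following holds for $h\ge C_\eps$ and all $Z,K,X$. For every state with $\langle H\rangle\le K$ there are an admissible pair $(\gamma,n)$ and a union $\Omega$ of at most $C_\eps K/h$ needles with
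\[
\langle H\rangle\ge h\,\EF[\gamma,n]-\eps K,\qquad
h\int\rho_\gamma\le\min\{K,\ \rho(\Omega)+\eps K,\ \mu(\Omega)+\eps K\}.
\]
\end{thm}

\begin{proof}
We use parameters $\delta,U,\omega,M$, put $L=\omega^{-2}$, and take limits in the order
\[
h\to\infty,\quad\text{then } M\to\infty,\quad\text{then }\omega\to0,\quad\text{then }U\to\infty,\quad\text{then }\delta\to0.
\]
In this proof $o(K)$ stands for $K$ times a quantity that vanishes in this iterated limit, uniformly in $Z,K,X$ and the state. Put $\sigma=\mu_g-\rho_g$. Corollary \ref{mf} and Lemma \ref{smear} give
\begin{equation}\label{s0}
\langle H\rangle\ge\T+D(\sigma)-KD(g)-o(K),\qquad D(\sigma)+A(\mu_g)+A(\rho_g)\le C_\delta K .
\end{equation}

{\it Step 1: Removal of dense regions.}
Let $\Sigma=\{\mu_g+\rho_g>M^4\}$ and $\theta=\min\{1,\dist(\cdot,\Sigma)/M\}$. A $\delta$-ball centered in $\Sigma$ has $(\mu+\rho)$-mass above $M^4|B_\delta|$. A maximal disjoint family of such balls thus has at most $C_\delta K/M^4$ members, and the doubled balls cover $\Sigma$. Hence $\Sigma'=\{\dist(\cdot,\Sigma)\le M+2\}$ has volume at most $C_\delta K/M$. By H\"older's inequality,
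\begin{equation}\label{s1a}
\mu_g(\Sigma')+\rho_g(\Sigma')\le C_\delta M^{-2/5}K .
\end{equation}
Since $\|\theta\phi\|_\omega\le(1+(M\omega)^{-1})\|\phi\|_\omega$, (\ref{dual}) gives
\begin{equation}\label{s1b}
D(\sigma)\ge D_\omega(\sigma)\ge D_\omega(\theta\sigma)-o(K).
\end{equation}
Where $\theta>0$ we have $\rho_g\le M^4$. Therefore, by (\ref{kin}) applied to $\Gamma_g$,
\begin{equation}\label{s1c}
\|\partial_s(\theta\rho_g)\|_2^2\le2M^{-2/3}\int\rho_g^{5/3}+8M^4h^{-2}\T .
\end{equation}

{\it Step 2: Sliding the nuclei along the field.}
Let $\bar f=L^{-1}\int_0^Lf(\cdot-te_3)\,dt$, and put $n=\overline{\theta\mu_g}$ and $\rho'=\overline{\theta\rho_g}$. Then
\begin{equation}\label{s2a}
A(n)\le C_\delta K,\qquad\|\partial_sn\|_1\le2K/L,\qquad\|\partial_s\rho'\|_1\le2K/L .
\end{equation}
The quadratic form $V(f)=D_\omega(f)-D_\omega(\bar f)$ satisfies $0\le V(f)\le CL^2\omega^{-2}\|\partial_sf\|_2^2$, as one sees by Fourier transformation. We also have $V(\theta\sigma)\le C_\delta K$. By (\ref{s1c}) and the Schwarz inequality,
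\begin{equation}\label{s2b}
D_\omega(\theta\sigma)=D_\omega(n-\rho')+V(\theta\sigma)\ge D_\omega(n-\rho')+V(\theta\mu_g)-o(K).
\end{equation}
Let $g_k=g(\cdot-X_k)$. Replace each nucleus independently by a point with the sub-probability density $\theta g_k$, deleting it with the remaining probability. Then shift all points by a common $te_3$, with $t$ uniform in $[0,L]$. This process has density $n$, and
\[
I_\omega(\PP)=V(\theta\mu_g)-\sum_kD_\omega(\theta g_k).
\]
All but at most $\mu_g(\Sigma')$ of the nuclei have $\theta g_k=g_k$, and $D_\omega(g)\ge D(g)-\omega/2$. Lemma \ref{planes} therefore gives $V(\theta\mu_g)-KD(g)\ge\I(n)-o(K)$. By Lemma \ref{local} (ii) and (\ref{s2a}) we may replace $\I(n)$ by $\W(n)$. Together with (\ref{s0}), (\ref{s1b}) and (\ref{s2b}), this yields
\begin{equation}\label{s2}
\langle H\rangle\ge\T+\W(n)+D_\omega(n-\rho')-o(K),\qquad D_\omega(n-\rho')\le C_\delta K .
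\end{equation}

{\it Step 3: The lowest Landau band.}
The operators $\gamma^0_y=\langle\varphi_y|\Gamma_g|\varphi_y\rangle$ on $L^2(\R)$ lie between $0$ and $1$, cf.\ \cite{LSYa}. The charge density of $\Pi\Gamma_g\Pi$ is $\rho_0(y,s)=\frac h{2\pi}\gamma_y^0(s,s)$. It belongs to $\M$ by (\ref{kin}), and
\begin{equation}\label{s3a}
\frac{h^3}{2\pi}\int\tr(p_3^2\gamma_y^0)\,dy\le\T,\qquad\int\rho_0\le K .
\end{equation}
We have $Z^{-1}\tr(1-\Pi)\Gamma_g\le\T/(2bh^2)$. The Schwarz inequality for traces then gives $\|\rho_0-\rho_g\|_1\le Z^{-1}\|\Gamma_g-\Pi\Gamma_g\Pi\|_1\le CK/h$. Moreover $\|\partial_s\rho_g\|_1\le CK/h$ by (\ref{kin}). With (\ref{s1a}) we obtain
\begin{equation}\label{s3b}
U\|\rho_0-\rho_g\|_1+U\|\rho_0-\rho'\|_1=o(K).
\end{equation}

{\it Step 4: Two cutoffs.}
Let $\tilde n=n1(n>1/U)$. Since $n\le\bar\mu*g$, the covering argument of Step 1 puts $\{n>1/U\}$ inside at most $C_\delta UK$ balls of radius $2$, with centers $(y_j,s_j)$. With $R=\exp(U^4)$ define
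\[
\zeta(y,s)=\max_j\eta_R(y-y_j)\,1(|s-s_j|\le2).
\]
An empty maximum is $0$. Then $\zeta=1$ where $\tilde n>0$, and
\begin{equation}\label{s4a}
\|\nabla_y\zeta\|_2^2\le C_\delta U^{-3}K,\qquad|\supp\zeta|\le C_{\delta,U}K .
\end{equation}
The volume bound persists if we enlarge each cross section of $\supp\zeta$ to a union of unit lattice squares.

Call a needle heavy if its $\rho_g$-mass $a$ is at least $\omega h$, and let $\Omega_0$ be the union of the heavy needles. There are at most $K/(\omega h)$ of them. For any other needle, let $\lambda(s)$ be the integral of $\rho_g$ over its cross section, and let $k$ be the integral of $h^2|\partial_s\sqrt{\rho_g}|^2$ over the needle. If $k\le a/\omega$, then
\[
\sup\lambda\le a/h+\int|\lambda'|\le(a+2\sqrt{ak})/h\le3\sqrt\omega .
\]
The needles with $k>a/\omega$ have total mass at most $\omega\T$, by (\ref{kin}). Hence $\rho_g(\supp\zeta\setminus\Omega_0)\le C_{\delta,U}\sqrt\omega K$, and by (\ref{s3b})
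\begin{equation}\label{s4b}
U\rho_0(\supp\zeta\setminus\Omega_0)=o(K).
\end{equation}

Write the heavy needles as $Q_j\times I_j$ and pick $y_j'\in Q_j$. With $R'=\exp(\omega^{-3})$ define
\[
\chi(y,s)=\max_j\eta_{R'}(y-y_j')\,\big(1-\omega\dist(s,I_j)/h\big)_+ .
\]
Let $\Omega$ be the union of the needles that meet the $\delta$-neighborhood of $\supp\chi$. It consists of at most $C_\omega K/h$ needles. We have $\chi=1$ on $\Omega_0$, $|\partial_s\chi|\le\omega/h$, and $\|\nabla\chi\|_2^2\le(C\omega+C_\omega h^{-2})K$. By (\ref{dual}) and (\ref{s0}), the last bound implies $\int\chi^2\sigma=o(K)$. Thus $\tilde\rho=\chi^2\rho_0$ satisfies
\begin{equation}\label{s4c}
\int\tilde\rho\le K,\qquad\int\tilde\rho\le\min\{\rho(\Omega),\mu(\Omega)\}+o(K).
\end{equation}
The operators $\tilde\gamma_y=\chi(y,\cdot)\gamma_y^0\chi(y,\cdot)$ have the density $\tilde\rho$, and by (\ref{s3a})
\begin{equation}\label{s4d}
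\frac{h^3}{2\pi}\int\tr(p_3^2\tilde\gamma_y)\,dy\le(\sqrt\T+\omega\sqrt K)^2=\T+o(K).
\end{equation}

{\it Step 5: Screening.}
It remains to pass from $D_\omega$ to the larger quantity $D_\perp$. We do this by changing the nuclear density. Adding nuclei does not increase $\W$, and we charge a price $U$ for removing them. On the set $0\le n'\le\tilde n+\tilde\rho$, which is convex and weakly compact in $L^{5/3}$, consider
\[
F(n',\phi)=\int\phi(n'-\tilde\rho)-\frac1{8\pi}\|\nabla_y\phi\|_2^2+U\int(\tilde n-n')_+,\qquad\phi\in C_0^\infty(\R^3).
\]
This is convex and weakly lower semicontinuous in $n'$, and concave in $\phi$. By the minimax theorem \cite{Fan}, $\min_{n'}\sup_\phi F=\sup_\phi\min_{n'}F$.

Given $\phi$, take $n'=\tilde n+\tilde\rho$ where $\phi<0$, $n'=\tilde n$ where $0\le\phi\le U$, and $n'=0$ where $\phi>U$. With $\tilde\phi=\min(\phi_+,U)$ we then have, pointwise,
\[
\phi(n'-\tilde\rho)+U(\tilde n-n')_+\le\tilde\phi(\tilde n-\tilde\rho),\qquad|\nabla_y\tilde\phi|\le|\nabla_y\phi| .
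\]
Hence there is an $n'$ with
\begin{equation}\label{s5a}
D_\perp(n'-\tilde\rho)+U\int(\tilde n-n')_+\le\sup_{0\le\phi\le U}\Big\{\int\phi(\tilde n-\tilde\rho)-\frac1{8\pi}\|\nabla_y\phi\|_2^2\Big\},
\end{equation}
where $\phi$ is Lipschitz and has compact support.

For such a $\phi$ let $\psi$ be the average of the translates of $\zeta\phi$ by $te_3$, $0\le t\le1/\omega$. Then
\[
\int\phi(\tilde n-\tilde\rho)\le\int\zeta\phi\,(n-\chi^2\rho_0)\le\int\zeta\phi\,(n-\rho')+o(K)\le\int\psi(n-\rho')+o(K).
\]
The second inequality uses (\ref{s3b}) and (\ref{s4b}). The error in the third is at most $4UK/(\omega L)=4U\omega K$, by (\ref{s2a}). Since $\|\partial_s\psi\|_2\le2\omega\|\zeta\phi\|_2$, (\ref{s4a}) gives
\[
\|\psi\|_\omega\le\|\nabla_y\phi\|_2+(C_\delta U^{-1/2}+C_{\delta,U}\,\omega)\sqrt K .
\]
By (\ref{dual}), $\int\psi(n-\rho')\le\|\psi\|_\omega(D_\omega(n-\rho')/2\pi)^{1/2}$. Maximizing over the number $\|\nabla_y\phi\|_2$ in (\ref{s5a}), we get
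\begin{equation}\label{s5b}
D_\perp(n'-\tilde\rho)+U\int(\tilde n-n')_+\le D_\omega(n-\rho')+o(K).
\end{equation}
In particular $\int(\tilde n-n')_+\le C_\delta K/U$. Splitting according to whether $n>1/U$, and using the Schwarz inequality, we find
\[
\int(n-n')_+^{4/3}\le U^{-1/3}K+C_\delta U^{-1/2}K .
\]
Lemma \ref{local} (i) now gives $\W(n')\le\W(n)+o(K)$. Insert this, (\ref{s4d}) and (\ref{s5b}) into (\ref{s2}):
\[
\langle H\rangle\ge\frac{h^3}{2\pi}\int\tr(p_3^2\tilde\gamma_y)\,dy+\W(n')+D_\perp(n'-\tilde\rho)-o(K).
\]
The three terms add up to $h\EF$ evaluated at the admissible pair $h\tilde\gamma_y(hs,hs')$, $n'(y,hs)$. The mass of this pair is $h^{-1}\int\tilde\rho$, so (\ref{s4c}) completes the proof.
\end{proof}

\subsection{Upper bound}

Surplus electrons will be put into a wave packet $w$. Cut off $\varphi_0$ smoothly to a square of side $b^{-1/2}\ln b$, multiply by a smooth bump of length $h\ln b$ in $s$, and normalize. The support lies in a box of volume $(\ln b)^3/Z$. The transverse kinetic energy comes only from the cutoff and is smaller than any power of $1/b$. Since $b\ge h$, we have, uniformly in $Z$ as $h\to\infty$,
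\begin{equation}\label{packet}
h^2\langle w,Pw\rangle\to0,\qquad D(|w|^2)\le C/h,\qquad|w|^2\le CZ .
\end{equation}

We also use Lieb's variational principle \cite{L2}. Every $0\le\Gamma\le1$ with $\tr\Gamma=N$ is the one-particle density matrix of an $N$-fermion state whose Coulomb repulsion does not exceed the direct term. In that state
\begin{equation}\label{lieb}
\langle H\rangle\le\T(\Gamma)+J(X,\rho_\Gamma)\quad\text{for all }X .
\end{equation}

\begin{thm}[Trial molecules]\label{upper}
Fix $m,\eps>0$ and put $K=\lceil mh\rceil$. For $h$ large, uniformly in $Z$, there are $X=(X_1,\dots,X_K)$ and $0\le\Gamma\le1$ with $\tr\Gamma=ZK$ such that
\[
\T(\Gamma)+J(X,\rho_\Gamma)\le h(E^{\rm F}(m)+\eps),\qquad A(\rho_\Gamma)\le C_{m,\eps}h .
\]
For fixed $Z$, the nuclei and the support of $\rho_\Gamma$ can be put in a ball of radius $O(h^2)$.
\end{thm}

\begin{proof}
By Lemma \ref{const} there is an admissible pair with $\int\rho_\gamma=\int n<m$ and $\EF[\gamma,n]\le E^{\rm F}(m)+\eps/3$. Constants may now depend on this pair. Let $\gamma_y^h(s,s')=h^{-1}\gamma_y(s/h,s'/h)$. Let $0\le\chi_0(y)\le1$ be smooth, of compact support, and equal to $1$ within distance $1$ of the projection of $\supp\rho_\gamma$ on $\R^2$. Put
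\[
\Gamma'=\chi_0\Big(\frac b{2\pi}\int|\varphi_y\rangle\langle\varphi_y|\otimes\gamma_y^h\,dy\Big)\chi_0 .
\]
Then $0\le\Gamma'\le1$ and $\tr\Gamma'\le ZK$. The density is $\rho=\chi_0^2\,(\rho_\gamma^h*G_b)$, with convolution in $y$.

Let $G'=G_b1(|y|\le1)$, so that $\|G_b-G'\|_1=e^{-b/2}$. The difference $\rho-\rho_\gamma^h*G'$ is exponentially small in $L^1\cap L^{5/3}$. The localization error $h^2\int|\nabla\chi_0|^2(\rho^h_\gamma*G_b)$ is exponentially small as well. With $n_h=n^h*G'$ we therefore have
\[
\T(\Gamma')\le\frac h{2\pi}\int\tr(-\partial_s^2\gamma_y)\,dy+o(h),\qquad D(n_h-\rho)\le hD_\perp(n-\rho_\gamma)+o(h).
\]
Lemma \ref{local} (ii) and (i) give $\I(n_h)\le h\W(n*G')+o(h)\le h\W(n)+o(h)$. By Lemma \ref{local} (iii) and (\ref{EJ}) there is a process with density $n_h$ such that
\[
\T(\Gamma')+\EE J(X',\rho)\le h(E^{\rm F}(m)+2\eps/3),\qquad\Var\#X'\le Ch .
\]
By Chebyshev's inequality the event $\#X'>K$ has probability $O(1/h)$. Since $J\ge-C(\#X'+h)$ by (\ref{sm1}), this event contributes at least $-C\sqrt h$ to $\EE J$. So some $X'$ with $\#X'\le K$ satisfies the same energy bound up to $o(h)$.

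Now add $K-\#X'$ nuclei. Add also magnetic translates of $|w\rangle\langle w|$ to $\Gamma'$, the last one with fractional weight, until the trace is $ZK$. Keep the new objects at distance at least $h^{5/3}$ from each other and from the old ones. The total charge is $O(h)$, so the new interactions are $O(h^{1/3})$. The new kinetic and self-energies are $o(h)$, and $A(\rho_\Gamma)\le Ch$, by (\ref{packet}). For fixed $Z$ there are $O(h)$ new objects, and they fit on a cubic grid of diameter $O(h^2)$.
\end{proof}

\section{Proof of the QM limit theorems}

\subsection{The ground state energy}

Moving clusters apart shows that $E^{\rm QM}$ is subadditive in $K$ and nonpositive. We write $E(K)$ for $E^{\rm QM}$ in the scaled units. Theorem \ref{lower} gives, uniformly in $K$ and $Z$ as $h\to\infty$,
\[
E(K)\ge hE^{\rm F}(K/h)-o(1)K\ge-(c_*+o(1))K .
\]
Since $E^{\rm F}$ is continuous, this is the lower bound in Theorem \ref{main} for $0<m\le\infty$. If $m=0$, the set $\Omega$ is eventually empty. Then $h\int\rho_\gamma\le\eps K$, and $0\ge E(K)\ge-(c_*+1)\eps K$. This settles the case $m=0$.

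For the upper bound fix $0<m'<m$ and put $K_0=\lceil m'h\rceil$. Theorem \ref{upper} and (\ref{lieb}) give $E(K_0)\le hE^{\rm F}(m')+o(h)$. If $m<\infty$, use $E(K)\le E(K_0)$ and let $m'\to m$. If $m=\infty$, use $E(K)\le\lfloor K/K_0\rfloor E(K_0)$ and optimize over $m'$.

The limit on the left of (\ref{bulk}) exists by subadditivity, and (\ref{bulk}) follows from the case $m=\infty$. With Lemma \ref{const} this proves Theorem \ref{main}.

\subsection{Upper bound on the partition function}

From here on $Z$ is fixed, and $K\to\infty$ before $h\to\infty$. In the scaled units $|\Lambda|=Ke^S$, where
\[
S=-\ln(\varrho\ell^3)=\ln(B^{6/5}/\varrho)+O(1)\ge6\ln h-C .
\]
Let $\tau=T\ell/Z^2$ be the scaled temperature and $S_*=(Z+1)S$. Then $\tau S_*\to c_*t$. We compute $\ZZ$ and $\ZZ_0$ with the scaled measure $dX$, which does not affect their ratio. We shall show that
\begin{equation}\label{goal}
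\frac{\ln\ZZ_0}{KS_*}\to1,\qquad\frac{\ln\ZZ}{KS_*}\to\max\{1,1/t\}.
\end{equation}

Given $\eps>0$ there is $\eps'>0$ such that, for large $h$, every state and every $X$ satisfy
\begin{equation}\label{loc}
\langle H\rangle\ge\eps'\T-c_*\min\{\rho(\Omega),\mu(\Omega)\}-\eps K
\end{equation}
for some union $\Omega$ of at most $C_\eps K/h$ needles. If $\langle H\rangle\le K$, this follows from Theorem \ref{lower} and $\T\le CK$. Otherwise $\T\le C\langle H\rangle$ by (\ref{mfb}), and we take $\Omega=\emptyset$.

Only needles that meet $\Lambda$ matter, and for large $K$ there are at most $2|\Lambda|/h$ of these. The number of possible sets $\Omega$ is therefore at most $\exp(C_\eps KS/h)$.

Let $N_\Omega$ be the number of electrons in $\Omega$, so that $\langle N_\Omega\rangle=Z\rho(\Omega)$. Then
\[
c_*\min\{\rho(\Omega),\mu(\Omega)\}\le(c_*-\tau S_*)_+K+\tau S\big(\langle N_\Omega\rangle+\mu(\Omega)\big).
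\]
Apply (\ref{loc}) to the electronic Gibbs state at fixed $X$. Put $\beta=\eps'h^2/(Z\tau)$, and let $P_\Lambda$ be the Dirichlet operator. The Gibbs variational principle gives
\[
\tr e^{-H/\tau}\le e^{[(c_*-\tau S_*)_++\eps]K/\tau}\sum_\Omega e^{S\mu(\Omega)}\,\frac1{N!}\Big(\tr e^{-\beta P_\Lambda+S1_\Omega}\Big)^N .
\]
The diagonal of $e^{-\beta P}$, summed over spin, is $\frac b{2\pi}(4\pi\beta)^{-1/2}\coth(\beta b)\le C_\eps$. Bound $P_\Lambda$ from below by $P$ plus a large potential outside $\Lambda$, use the Golden-Thompson inequality, and let that potential tend to infinity. This shows that the last trace is at most
\[
C_\eps(|\Lambda|+e^S|\Omega|)\le C_\eps Ke^S .
\]
Likewise $\int_{\Lambda^K}e^{S\mu(\Omega)}dX\le(C_\eps Ke^S)^K$. By Stirling's formula,
\[
K^{-1}\ln\ZZ\le\tau^{-1}[(c_*-\tau S_*)_++\eps]+S_*+C_\eps(1+S/h).
\]
Since $\eps$ is arbitrary, this is the upper bound for $\ZZ$ in (\ref{goal}). The same heat kernel estimate with $\Omega=\emptyset$ gives $K^{-1}\ln\ZZ_0\le S_*+C$.

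\subsection{Lower bound on the partition function}

Take an electronic state with entropy $\mathcal S$ and a symmetric probability density $\pi_K$ on $\Lambda^K$. The Gibbs variational principle gives
\begin{equation}\label{gibbs}
\ln\ZZ\ge-\tau^{-1}\int\langle H\rangle\,\pi_K\,dX+\mathcal S-\int\pi_K\ln(K!\,\pi_K)\,dX .
\end{equation}
We use one trial state for each phase.

{\it The plasma.} For large $K$, the cube $\Lambda$ contains $\mathcal N\ge Z|\Lambda|/(2(\ln b)^3)$ magnetic translates $w_j$ of $w$ with disjoint supports. Take the uniform mixture of all their $N$-particle Slater determinants. Let the nuclei be independent with density $f=\mathcal N^{-1}\sum_j|w_j|^2\le C/\mathcal N$. Two given orbitals are both occupied with probability at most $(N/\mathcal N)^2$. The mean Coulomb energy is therefore at most
\[
(K^2-2K^2+K(K-1))D(f)\le0 .
\]
The kinetic energy is $o(1)K$ by (\ref{packet}). The last two terms of (\ref{gibbs}) add up to at least
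\[
N\ln(\mathcal N/N)+K\ln(\mathcal N/(CK))\ge KS_*(1-o(1)).
\]
Hence both $\ln\ZZ$ and $\ln\ZZ_0$ are at least $KS_*(1-o(1))$.

{\it The condensate.} By Theorem \ref{upper} with a suitable $m$, there is a neutral molecule with $K_0=\lceil mh\rceil$ nuclei, radius $O(h^2)$ and $\T+J\le-(c_*-\eps)K_0$. Place $\lfloor K/K_0\rfloor$ copies on a cubic lattice in $\Lambda$. Put the remaining particles near one more lattice site, as at the end of the proof of Theorem \ref{upper}. The lattice spacing $d$ can be chosen with $d^3\ge K_0e^S/C\ge h^7/C$, so $d\gg h^2$.

Inversion of a cluster about its lattice site preserves its energy. Average over independent inversions. The mean charge distribution of each cluster is then neutral and even, so it has no dipole moment. Two clusters at distance $r\geq d$ thus have mean interaction $O(h^{10}r^{-5})$, and the sum over the lattice is $O(h^{-5/3})$ per cluster. We can therefore choose the inversions so that the resulting $X^0$ and $\Gamma$ satisfy
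\[
\T(\Gamma)+J(X^0,\rho)\le-(c_*-2\eps)K,\qquad A(\rho)\le C_\eps K .
\]

For the electrons take the state that (\ref{lieb}) associates with $\Gamma_g$. Let $\pi_K$ be the symmetrization of $\prod_kg(X_k-X_k^0)$, and let $\mu$ now refer to $X^0$. By (\ref{sm1}), with $\delta$ small depending only on $\eps$, the mean energy is at most
\[
\T(\Gamma)+D(\mu_g-\rho_g)-KD(g)\le-(c_*-3\eps)K .
\]
Moreover $K!\,\pi_K(X)\le\prod_k\mu_g(X_k)$. By (\ref{sm2}),
\[
\int\pi_K\ln(K!\,\pi_K)\le\int\mu_g\ln\mu_g\le CA(\mu_g)\le C_\eps K .
\]
Thus $K^{-1}\ln\ZZ\ge(c_*-3\eps)/\tau-C_\eps$. Since $\tau S_*\to c_*t$, this completes the proof of (\ref{goal}).

The assertion about $F^{\rm ex}$ follows from (\ref{goal}) on multiplying by $\tau S_*$. The function $\ln\ZZ/(KS_*)$ is convex in $v=T_{\rm c}/T$. Its derivative is $-\bar E/(KZ^{9/5}B^{2/5})$ times a factor that tends to $1/c_*$. By convexity this derivative converges to that of $\max\{1,v\}$ for $v\ne1$. This gives the assertion about $\bar E$ and proves Theorem \ref{cond}.

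\section{Conclusions}

For $B\gg Z^3$ the filament functional gives the energy of neutral molecules of every size, up to an error $o(Z^{9/5}B^{2/5})$ per nucleus. It describes the saturation at $K\sim(B/Z^3)^{1/5}$, and its constant $c_*$ determines both the cohesive energy of bulk matter and the condensation temperature.

These results concern the nonrelativistic model with classical nuclei, and the proof gives no rate of convergence. The transition in Theorem \ref{cond} becomes sharp as $B\to\infty$; we have not shown that the free energy is singular at finite $B$. The value of $c_*$ and the structure of the optimal states also remain to be found, in particular whether they are modulated along the field and how strongly neighboring chains attract each other. A further open problem is the equation of state at densities of order $\ell^{-3}$ and temperatures of order $B^{2/5}$, where the critical point of \cite{LS} should lie.

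\end{document}
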